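\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\arc}[1]{\gamma_{#1}}
\newcommand{\len}[1]{\ell_{#1}}
\newcommand{\seg}[1]{\overline{#1}}
\newcommand{\setm}{\smallsetminus}
\DeclareMathOperator{\arcsec}{arcsec}

\title{A triangle on a quadrisecant gives better lower bounds\\
for ropelength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By building a special triangle on an alternating quadrisecant, we prove that
every nontrivial knot has ropelength more than $16.12$. Earlier bounds were
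$15.66$ and, recently, $15.756$. We also prove that a nontrivial knot other
than a trefoil has ropelength more than $16.39$. Since trefoils with
ropelength under $16.372$ have been constructed by computer, the trefoil is
the shortest nontrivial knot.
\end{abstract}

\section{Introduction}

How much rope of unit diameter is needed to tie a closed knot, and which knot
needs the least? These are the most basic questions about ropelength.

Following Gonzalez and Maddocks~\cite{gm}, we take the \emph{thickness} of a
closed space curve to be the infimal diameter of a circle meeting it in three
points. Its \emph{ropelength} is its length after it has been scaled to
thickness one. (Authors who measure the radius of the rope get values twice
as large as ours.) Cantarella, Kusner and Sullivan~\cite{cks} showed that
curves of positive thickness are $C^{1,1}$, and that ropelength attains its
minimum in each tame knot type.

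They also proved that nontrivial knots have ropelength more than $10.72$, and
Diao~\cite{diao} raised this to~$12$. Denne, Diao and Sullivan~\cite{dds}
reached $15.66$, using Denne's theorem~\cite{denne} that knots have essential
alternating quadrisecants. That bound stood for two decades.
Klotz~\cite{klotz} reports an improvement to $15.756$ (that is, $31.512$ for
rope of unit radius), obtained by Schoen in 2026. We know this result only
through Klotz's account, where it is listed as the best available bound for
all knots with three to eight crossings. In the other direction,
Przyby{\l} and Piera\'nski~\cite{pp} have computed a trefoil, made of circular
arcs, whose ropelength is less than $16.3715$.

The argument of~\cite{dds} cuts the knot at the four points of a quadrisecant
and estimates the four arcs one at a time. Here we start from the same
quadrisecant, but also use the fact that different arcs must avoid each other.
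We show that a short knot has a fifth point which, with the two middle points
of the quadrisecant, forms a special triangle: the arc of the knot between any
two vertices wraps around the third. Adding up angles then gives length at
least $5\pi\approx15.708$. Equality would require the three arcs to lie in the
plane of the triangle, where they would cross as in the usual picture of a
trefoil. Estimating the cost of separating the strands at two of these
crossings, we find that every nontrivial knot has ropelength more than $16.12$
(Theorem~\ref{thm:main}). The upper and lower bounds now differ by less than
$1.6\%$.

The triangle also gives us generators and relations for the knot group. From
these we deduce that a nontrivial knot with ropelength less than
$14\pi/3+\sqrt3\approx16.393$ is a trefoil (Theorem~\ref{thm:other}). Together
with the upper bound above, this answers the second of our two questions. The
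proofs of our lower bounds make no use of a computer.

\section{Definitions and known results}

Throughout, $K\subset\R^3$ is an oriented knot of unit thickness, $L$ is its
length, and $X:=\R^3\setm K$. We keep the notation of~\cite{dds}. Thus
$\arc{ab}$ is the closed subarc running forwards from $a$ to $b$, its length is
$\len{ab}$, and $B(a)$ is the open ball of radius one about~$a$. We need the
following consequences of thickness \cite[Lemmas 3.1 and 3.3]{dds}.

\begin{lemma}\label{lem:thick}
Let $a,b\in K$.
\begin{enumerate}
\item The set $K\cap B(a)$ is one unknotted arc, transverse to the spheres
about~$a$. In particular, $\pi_1(B(a)\setm K)$ is generated by a meridian.
\item If $\len{ab}$ and $\len{ba}$ are both at least $\pi/2$, then $|a-b|\ge1$.
\item Radial projection of $K\setm\{a\}$ onto $\partial B(a)$ does not
lengthen any arc.
\end{enumerate}
\end{lemma}

The next notion is due to Kuperberg~\cite{kup}; we use the version
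in~\cite[Section 5]{dds}.

\begin{definition}
Given distinct $a,b\in K$, let $S$ be a simple arc joining them and otherwise
missing~$K$. Let $\delta\subset X$ be a parallel copy of the loop
$\arc{ab}\cup S$ whose linking number with $K$ is zero. The arc $\arc{ab}$ is
\emph{essential} if there are arcs $S$, arbitrarily $C^0$--close to the
segment $\seg{ab}$, for which $\delta$ is not null-homotopic in~$X$. The secant
$ab$ is \emph{essential} if $\arc{ab}$ and $\arc{ba}$ both are.
\end{definition}

When $\delta$ is null-homotopic, $S$ can be homotoped to run alongside $K$, so
the meridian at $b$, carried along $S$, agrees in $\pi_1(X)$ with the meridian
at~$a$. Hence the secant $ab$ is essential if these meridians disagree for arcs
$S$ arbitrarily close to~$\seg{ab}$. (Such secants are called strongly
essential in~\cite{dds}.)

\begin{lemma}\label{lem:ess}
An essential arc $\arc{qp}$ contains a point $y$ with $|y-p|\ge2$ and
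$\len{yp}\ge\pi$.
\end{lemma}

\begin{proof}
This is the argument of \cite[Section 8]{dds}. By \cite[Lemma 8.1]{dds},
essential arcs have length at least $\pi$, and essential secants have length at
least~$1$. Being essential is a closed condition, so there is a last point
$y\in\arc{qp}$ for which $\arc{yp}$ is essential. This arc is a limit of
inessential ones. By \cite[Theorem 7.1]{dds}, the segment $\seg{yp}$ therefore
contains a point $x\in K$ such that $yx$ and $xp$ are essential secants. Thus
$|y-p|\ge2$.
\end{proof}

\begin{definition}
An \emph{alternating quadrisecant} consists of four points of $K$ which lie in
the order $abcd$ along a line, and in the cyclic order $acbd$ along~$K$
(suitably oriented). It is \emph{essential} if the secant $bc$ is essential.
\end{definition}

Our starting point is the theorem of Denne~\cite{denne}, stated in this form in
\cite[Theorem 9.6]{dds}.

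\begin{theorem}\label{thm:denne}
Essential alternating quadrisecants exist for all nontrivial $C^{1,1}$ knots.
\end{theorem}

\section{Arcs seen from a point of the knot}

We split the length of an arc into an angular part and a remainder.

\begin{definition}
Let $o\in K$, and let $\gamma$ be a subarc of $K\setm\{o\}$. We write
$\Theta_o(\gamma)$ for the length of the radial projection of $\gamma$ to
$\partial B(o)$, and call
$E_o(\gamma):=\ell(\gamma)-\Theta_o(\gamma)$ the \emph{excess} of~$\gamma$. We
also set
\[
\phi(r):=\sqrt{r^2-1}-\arcsec r\quad(r\ge1),\qquad \phi(r):=0\quad(0\le r\le1).
\]
\end{definition}

Both $\Theta_o$ and $E_o$ are additive over subarcs. We have
$\Theta_o(\arc{ab})\ge\angle aob$, and $E_o\ge0$ by Lemma~\ref{lem:thick}. For
$r\ge1$, our $\phi$ is the function $f-\pi/2$ of \cite[Section 4]{dds}, and
$\phi'(r)=\sqrt{1-r^{-2}}\le1$. The following is a variant of the estimate
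given there for arcs avoiding a ball; our arcs are allowed to enter the ball.

\begin{lemma}\label{lem:excess}
Suppose the ends of $\gamma$ are at distances $R_0$ and $R_1$ from~$o$. Then
\begin{enumerate}
\item $E_o(\gamma)\ge|\phi(R_0)-\phi(R_1)|$;
\item $E_o(\gamma)\ge(R_0\sin\alpha-\alpha)+(R_1\sin\beta-\beta)$ whenever
$\alpha,\beta\ge0$ and $\alpha+\beta\le\Theta_o(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize $\gamma$ by arclength. Let $R$ be the distance from $o$, and let
$\sigma$ be the length traced so far by the projection, so that
$R'^2+R^2\sigma'^2=1$. We have $\sigma'+\phi'(R)|R'|\le1$, by
Lemma~\ref{lem:thick}(3) where $R\le1$ and by Cauchy--Schwarz where $R\ge1$.
Integrating gives~(1).

On the shortest initial subarc with $\Theta_o=\alpha$, the function
$R\sin(\alpha-\sigma)$ goes from $R_0\sin\alpha$ to~$0$. Its derivative has
absolute value at most~$1$, so this subarc has excess at least
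$R_0\sin\alpha-\alpha$. The shortest final subarc with $\Theta_o=\beta$ is
treated in the same way. The two do not overlap, so (2) follows.
\end{proof}

\begin{corollary}\label{cor:excess}
If $\Theta_o(\gamma)\ge\pi/2$, then $E_o(\gamma)\ge\phi(R_i)$ for $i=0,1$. If
$\Theta_o(\gamma)\ge\pi$, then $E_o(\gamma)\ge\phi(R_0)+\phi(R_1)$, and also
$E_o(\gamma)\ge\phi(|y-o|)$ for every $y\in\gamma$.
\end{corollary}

\begin{proof}
We have $\phi(r)=r\sin\alpha-\alpha$, where $\alpha=\arcsec r<\pi/2$ if
$r\ge1$, and $\alpha=0$ otherwise. This gives the first two claims. For the
last, cut $\gamma$ at $y$; one of the pieces has $\Theta_o\ge\pi/2$.
\end{proof}

For an alternating quadrisecant $abcd$ we always write $s:=|b-c|$. The next
bounds come from \cite[Section 4]{dds}.

\begin{lemma}\label{lem:quad}
If $abcd$ is an essential alternating quadrisecant, then $s\ge1$ and
\[
\len{ac}\ge\pi+\phi(s),\qquad \len{bd}\ge\pi+\phi(s),\qquad \len{da}\ge\pi+s.
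\]
The arcs $\arc{cb}$ and $\arc{da}$ are at distance at least $1$ from each
other.
\end{lemma}

\begin{proof}
We have $s\ge1$ because $bc$ is essential. Corollary~\ref{cor:excess}, with
centers $b$ and $c$ respectively, bounds $\len{ac}$ and $\len{bd}$. Now
consider the planes through $c$ and $b$ perpendicular to the quadrisecant. By
Lemma~\ref{lem:thick}(3), the arc $\arc{da}$ needs length $\pi/2$ to reach the
first plane. It then needs $s$ to reach the second, and another $\pi/2$ to
reach~$a$. The last claim follows from Lemma~\ref{lem:thick}(2), since
$\arc{ac}$ and $\arc{bd}$ separate the two arcs along~$K$.
\end{proof}

\section{Length bounds for a pair of crossing arcs}

Suppose each of two arcs wraps around the starting point of the other, and they
end in a common half-plane. Taken separately, the shortest such arcs are
planar, and they cross. The next lemma measures the cost of keeping them apart.
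Its constants are chosen for the case $\psi_1=\pi/6$, $\psi_2=\pi/3$, which
will correspond to an equilateral triangle. The orientation of $K$ plays no
role here.

\begin{lemma}\label{lem:pair}
Let $o_1,o_2\in K$ be at distance $u\in[1,7/5]$, and let $\Pi$ be a closed
half-plane bounded by the line through them. For $\{i,j\}=\{1,2\}$, let
$\Gamma_i$ be a subarc of $K$ joining $o_j$ to a point $z_i\in\Pi$, where
$\angle o_jo_iz_i=\pi-\psi_i$ and $0\le\psi_i\le\pi/2$. Suppose $\Gamma_1$ and
$\Gamma_2$ are at distance at least $1$ from each other. If
\[
0\le\lambda\le\min\Bigl\{1,\ 2\sin\psi_1,\ \tfrac2{\sqrt3}\sin\psi_2\Bigr\},
\]
then
\[
\ell(\Gamma_1)+\ell(\Gamma_2)\ \ge\ 2\pi-\psi_1-\psi_2+2\phi(u)+0.208\,\lambda.
\]
\end{lemma}

\begin{proof}
Since $o_i\in\Gamma_j$, the arc $\Gamma_i$ avoids $B(o_i)$. Let
$e:=(o_2-o_1)/u$, let $n$ be the unit vector perpendicular to $e$ pointing into
$\Pi$, and let $\vartheta:=\arccos(3/5)$. By continuity there is a point
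$w_i\in\Gamma_i$ with $\angle o_jo_iw_i=\vartheta$. We can write
\[
w_1=o_1+R_1\bigl(\tfrac35e+\tfrac45\omega_1\bigr),\qquad
w_2=o_2+R_2\bigl(-\tfrac35e+\tfrac45\omega_2\bigr),
\]
where $R_i\ge1$ and the $\omega_i$ are unit vectors perpendicular to~$e$. Set
$T:=R_1+R_2-2\ge0$.

We first use the condition $|w_1-w_2|\ge1$. The component of $w_1-w_2$ along
$e$ is $\frac65-u+\frac35T$, which has absolute value at most $(1+3T)/5$. Hence
\[
25\le(1+3T)^2+16(R_1^2+R_2^2)-32R_1R_2\,\omega_1\cdot\omega_2 .
\]
Because $R_1^2+R_2^2\le1+(1+T)^2$, this gives
\[
32R_1R_2\,\omega_1\cdot\omega_2\le8+38T+25T^2\le(8+30T)(1+T).
\]
Since $R_1R_2\ge1+T$, we conclude that
\begin{equation}\label{eq:dot}
\omega_1\cdot\omega_2\le\tfrac14+\tfrac{15}{16}T.
\end{equation}

Next, the angle $\zeta_i:=\angle w_io_iz_i$ satisfies
\[
\cos\zeta_i=-\tfrac35\cos\psi_i+\tfrac45(\omega_i\cdot n)\sin\psi_i
=\cos(\pi-\psi_i-\vartheta)-\tfrac45(1-\omega_i\cdot n)\sin\psi_i .
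\]
Cosine is decreasing and $1$--Lipschitz on $[0,\pi]$, so
\[
\vartheta+\zeta_i\ge\pi-\psi_i+\tfrac45(1-\omega_i\cdot n)\sin\psi_i.
\]
Let $N:=(1+\sqrt3/8)^{1/2}$, so that $1.1<N<1.103$. By \eqref{eq:dot} and
concavity of the square root,
\[
\bigl|\tfrac12\omega_1+\tfrac{\sqrt3}2\omega_2\bigr|
=\bigl(1+\tfrac{\sqrt3}2\,\omega_1\cdot\omega_2\bigr)^{1/2}
\le N+\frac{15\sqrt3}{64N}\,T .
\]
Using the hypothesis on $\lambda$, we obtain
\begin{align}
\sum_i(\vartheta+\zeta_i)-(2\pi-\psi_1-\psi_2)
&\ge\tfrac45\lambda\Bigl(\tfrac{1+\sqrt3}2
 -\bigl(\tfrac12\omega_1+\tfrac{\sqrt3}2\omega_2\bigr)\cdot n\Bigr)\notag\\
&\ge\lambda\,(0.2104-0.3\,T).\label{eq:angles}
\end{align}

The term in $T$ will be cancelled by the excess. Let $\alpha:=\arcsec u<0.776$
and $\beta:=\arcsin(0.15\lambda)<0.151$. Then $\alpha+\beta<0.927<\vartheta$
and $\beta<\pi/2-\vartheta\le\zeta_i$. Cut $\Gamma_i$ at $w_i$, and apply
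Lemma~\ref{lem:excess}(2) with center $o_i$ to both pieces. We use the angle
$\alpha$ at $o_j$, the angle $\beta$ on each side of $w_i$, and the angle $0$
at~$z_i$. This gives
\[
\ell(\Gamma_i)\ge\vartheta+\zeta_i+\phi(u)+2(R_i\sin\beta-\beta).
\]
By convexity of the arcsine,
$4(\beta-\sin\beta)\le4\lambda(\arcsin0.15-0.15)\le0.0023\lambda$. Thus
\[
\sum_i2(R_i\sin\beta-\beta)=2T\sin\beta-4(\beta-\sin\beta)
\ge\lambda\,(0.3\,T-0.0023).
\]
Adding this to \eqref{eq:angles} completes the proof.
\end{proof}

\section{Essential secants through a given point}

The cone over an essential arc, from the midpoint of its chord, is a disk which
the knot has to cross. Coning arguments of this kind go back to
Pannwitz~\cite{pann}. We need to know that one of the crossings yields an
essential secant, so we keep track of meridians, much as in the proof of
\cite[Theorem 7.1]{dds}.

\begin{lemma}\label{lem:cone}
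Let $\arc{cb}$ be an essential arc, and let $m$ be the midpoint of $\seg{bc}$.
Then there is an essential secant $pq$ with $q\in\arc{cb}$ and $p\in\seg{mq}$.
\end{lemma}

\begin{proof}
Suppose not. For a convex open set $U$, the set $U\setm K$ is connected. Call
$U$ \emph{cyclic} if the image of $\pi_1(U\setm K)$ in $\pi_1(X)$ is generated
by one meridian. Linking number with $K$ then identifies this image with $\Z$,
so any loop in $U\setm K$ of linking number one generates it.

We claim that for each $q\in\arc{cb}$, the segment $\seg{mq}$ has a cyclic
neighborhood. If not, let $V_n$ be its $1/n$--neighborhood. Choose a basepoint
$q_n\in X$ within $1/n$ of $q$, and let $\mu_n\in\pi_1(X,q_n)$ be the meridian
coming from $B(q)$. Some loop in $V_n\setm K$ is not a power of~$\mu_n$. Cone
this loop to $q_n$, and perturb the resulting disk slightly to make it
transverse to~$K$. This expresses the loop as a product of finitely many
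lassos. Each follows a path, as close as we like to a straight segment, from
$q_n$ almost to a point of $K\cap V_n$; it then circles $K$ once and returns.
One of these lassos, around a point $p_n$ say, is different
from~$\mu_n^{\pm1}$.

After passing to a subsequence, $p_n\to p\in K\cap\seg{mq}$. We have $p\ne q$,
since otherwise the lassos would eventually lie in $B(q)$, contrary to
Lemma~\ref{lem:thick}(1). Extend the tail of each lasso by a short path back to
$q$, and by a short path alongside $K$ to~$p$. In general position these are
simple arcs converging to $\seg{qp}$, along which the meridians at $q$ and $p$
disagree. So $pq$ is essential, contrary to our assumption. This proves the
claim.

By compactness, we can divide $\arc{cb}$ into consecutive closed subarcs lying
in cyclic sets $U_1,\dots,U_k$, all of which contain~$m$. Choose a basepoint
$m'\in X$ common to all of them. Since $U_j\cap U_{j+1}$ is convex and meets
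$K$, it contains a loop at $m'$ of linking number one. Therefore all the $U_j$
determine the same cyclic subgroup $Z\subset\pi_1(X,m')$.

Now $\seg{bm}\subset U_k$ and $\seg{mc}\subset U_1$. So for any arc $S$ close
enough to $\seg{bc}$, the parallel $\delta$ of $\arc{cb}\cup S$ starts near $m$,
runs through $U_1,\dots,U_k$ in turn, and ends near~$m$. Join each point of
transition to $m'$ in the complement of $K$, within the intersection of the two
sets concerned. This shows that $\delta$ represents an element of~$Z$. Its
linking number is zero, so it is null-homotopic. Thus $\arc{cb}$ is not
essential, a contradiction.
\end{proof}

\section{The triangle of a short knot}

From now on we write
\[
\Lambda:=5\pi+\phi(2)=14\pi/3+\sqrt3=16.3928\ldots,
\]
where $\phi(2)=\sqrt3-\pi/3=0.6848\ldots$. We apply Lemma~\ref{lem:cone} to the
middle secant of a quadrisecant. If the knot is short, there is only one arc on
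which the new point $p$ can lie.

\begin{proposition}\label{pr:locate}
Suppose $L<\Lambda$. Let $abcd$ be an essential alternating quadrisecant, and
let $m$ be the midpoint of $\seg{bc}$. Then there are points $p\in\arc{da}$ and
$q\in\arc{cb}$ with $p\in\seg{mq}$.
\end{proposition}

\begin{proof}
Take the essential secant $pq$ from Lemma~\ref{lem:cone}. Assuming
$p\notin\arc{da}$, we will show that $L\ge\Lambda$. Reversing both the knot and
the quadrisecant if necessary, we may assume $p\in\arc{qd}$. By
Lemma~\ref{lem:quad},
\begin{align}
L&\ge\len{cb}+3\pi+s+2\phi(s),\label{eq:cb}\\
L&\ge\len{cd}+2\pi+s+\phi(s).\label{eq:cd}
\end{align}
Lemma~\ref{lem:ess} gives a point $y\in\arc{qp}$ with $|y-p|\ge2$ and
$\len{yp}\ge\pi$. Since $\arc{cp}\supset\arc{yp}$ and
$\arc{pc}\supset\arc{ac}$, we have $u:=|p-c|\ge1$.

Let $\psi:=\pi-\angle cpq$. The ray from $p$ pointing away from $q$ contains
$m$, so it comes within $s/2$ of~$c$. If $\psi>\pi/2$, this means $u\le s/2$,
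and in particular $s\ge2$. If $\psi\le\pi/2$, it means $u\sin\psi\le s/2$, so
$\psi\le\pi s/4<s$. Because $q\in\arc{cy}$, Corollary~\ref{cor:excess} also
gives
\begin{equation}\label{eq:cy}
E_p(\arc{cy})\ge\phi(2)\quad\text{and}\quad
\len{cy}\ge\pi-\psi+\phi(2)\qquad\text{if }\psi\le\pi/2.
\end{equation}

\smallskip
\emph{Case 1: $p\in\arc{qb}$.} Here $\len{cb}\ge\len{cy}+\pi$. If
$\psi\le\pi/2$, then \eqref{eq:cb} and \eqref{eq:cy} give
$L\ge\Lambda+s-\psi>\Lambda$. Otherwise $s\ge2$ and
$\len{cy}\ge2-u\ge2-s/2$, so \eqref{eq:cb} gives
$L\ge4\pi+3+2\phi(2)>\Lambda$.

\smallskip
In the remaining cases $p\in\arc{bd}\setm\{b\}$. Let $v:=|p-b|$,
$\theta_p:=\angle bpc$ and $\theta_c:=\angle bcp$. Since $p\in\seg{mq}$, we
have
\begin{equation}\label{eq:wrap}
\Theta_p(\arc{cb})\ge\angle cpq+\angle qpb=2\pi-\theta_p\ge\pi.
\end{equation}
Projecting from $c$ shows that $\len{pd}\ge\pi-\theta_c\ge\theta_p$.

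\smallskip
\emph{Case 2: $y\in\arc{bp}$.} Then $\arc{cy}\supset\arc{cb}$, so
\eqref{eq:wrap} and Corollary~\ref{cor:excess} give
$\len{cy}\ge2\pi-\theta_p+\phi(2)$. Thus
$\len{cd}=\len{cy}+\len{yp}+\len{pd}\ge3\pi+\phi(2)$, and $L>\Lambda$
by~\eqref{eq:cd}.

\smallskip
\emph{Case 3: $y\in\arc{qb}$.} Now \eqref{eq:wrap} and
Corollary~\ref{cor:excess} give $\len{cb}\ge2\pi-\theta_p+\phi(2)$, so
$L\ge\Lambda+s+2\phi(s)-\theta_p$ by~\eqref{eq:cb}. We may therefore assume
$\theta_p>s+2\phi(s)$. As $2+2\phi(2)>\pi$, this forces $s<2$. Hence
$\psi\le\pi/2$, and \eqref{eq:cy} applies.

Suppose first that $\theta_p\le\pi/2$. Lemma~\ref{lem:excess}(1) gives
$E_p(\arc{yb})\ge\phi(2)-\phi(v)$. Combining this with \eqref{eq:cb},
\eqref{eq:cy} and \eqref{eq:wrap}, we get
\[
L\ge\Lambda+\phi(2)-\bigl(\theta_p-s+\phi(v)\bigr).
\]
Since $\phi(2)>\pi/2-1$, it is enough to check that
$\theta_p-s+\phi(v)\le\pi/2-1$. This is clear if $v\le1$. If $v>1$, note that
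$\theta_p>s\ge v\sin\theta_p\ge2v\theta_p/\pi$. Thus $v<\pi/2$, and
$\theta_p-s\le\theta_p(1-2v/\pi)\le\pi/2-v$. Adding $\phi(v)\le v-1$ gives the
required inequality.

Suppose finally that $\theta_p>\pi/2$. Then $\rho:=|p-m|<s/2$, and $\rho>0$
because $u\ge1>s/2$. Let $\chi:=\angle pmb$. This is an exterior angle of the
triangle $pmc$, so $\chi=\psi+\theta_c$. Therefore
\[
\len{cd}\ge\bigl(\pi-\psi+\phi(2)\bigr)+\pi+(\pi-\theta_c)=3\pi+\phi(2)-\chi,
\]
and \eqref{eq:cd} gives $L\ge\Lambda+s+\phi(s)-\chi$. The expression
$u^2=\rho^2+\rho s\cos\chi+s^2/4$ is convex in $\rho\in[0,s/2]$, so
\[
1\le u\le\max\{s/2,\ s\cos(\chi/2)\}.
\]
As $s<2$, it follows that $\chi\le2\alpha$, where $\alpha:=\arcsec s$. Hence
\[
s+\phi(s)-\chi\ge\sec\alpha+\tan\alpha-3\alpha.
\]
The right side has derivative $1/(1-\sin\alpha)-3$, so its minimum on
$[0,\pi/2)$ is $\sqrt5-3\arcsin(2/3)>0.04$. Again $L>\Lambda$.
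\end{proof}

The triangle we want is $pcb$. We denote its angles by
$\theta_p,\theta_c,\theta_b$ and its sides by
\[
s=|b-c|,\qquad u=|p-c|,\qquad v=|p-b|.
\]
The six points now occur along $K$ in the cyclic order $c,q,b,d,p,a$. We call
$\arc{cb}$, $\arc{bp}$ and $\arc{pc}$ the arcs \emph{opposite} to $p$, $c$ and
$b$, respectively.

\begin{corollary}\label{cor:triangle}
In the situation of Proposition~\ref{pr:locate},
\begin{equation}\label{eq:fivepi}
L\ge5\pi+2\phi(s)+2\phi(u)+2\phi(v).
\end{equation}
The sides $s,u,v$ lie in $[1,\sqrt3)$, and each vertex is at distance less than
$2$ from every point of the opposite arc.
\end{corollary}

\begin{proof}
The sides are at least $1$ by Lemma~\ref{lem:quad}. The three opposite arcs
pass through $q$, $d$ and $a$, respectively, so
\[
\Theta_p(\arc{cb})\ge2\pi-\theta_p,\qquad
\Theta_c(\arc{bp})\ge2\pi-\theta_c,\qquad
\Theta_b(\arc{pc})\ge2\pi-\theta_b.
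\]
Each of these bounds is at least $\pi$, and their sum is $5\pi$. Thus
\[
L\ge5\pi+E_p(\arc{cb})+E_c(\arc{bp})+E_b(\arc{pc}),
\]
and Corollary~\ref{cor:excess} gives~\eqref{eq:fivepi}. The sides are less than
$\sqrt3$ because $2\phi(\sqrt3)>0.9>\phi(2)$. Finally, each of the three
excesses is less than $\phi(2)$, so the last claim also follows from
Corollary~\ref{cor:excess}.
\end{proof}

\section{Recognizing the trefoil}

The distance bounds in Corollary~\ref{cor:triangle} are enough to determine the
knot type. To see this we use a standard application of Scott's compact core
theorem~\cite{scott}. (Compare the work of Boileau, Jang and
Weidmann~\cite{bjw} on subgroups generated by meridians.)

\begin{lemma}\label{lem:core}
Let $H$ be a finitely generated subgroup of a knot group~$G$. If $H$ has first
Betti number one and contains a peripheral subgroup, then $H=G$.
\end{lemma}

\begin{proof}
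Let $M$ be the cover, corresponding to $H$, of the compact knot exterior
in~$S^3$. The boundary torus lifts homeomorphically to a component $F$
of~$\partial M$. Since $M$ is aspherical with finitely generated fundamental
group, Scott's theorem gives a compact three-dimensional submanifold
$C\subset M$ whose inclusion is a homotopy equivalence. The boundary of $C$ is
nonempty. It contains no sphere, because $C$ is aspherical and not
contractible. So the Euler characteristic satisfies
\[
1-b_1(C)+b_2(C)=\chi(C)=\tfrac12\chi(\partial C)\le0.
\]
As $b_1(C)=1$, we get $H_2(M;\Q)=0$. The class of $F$ in $H_2(\partial M;\Q)$
therefore comes from $H_3(M,\partial M;\Q)$. This is possible only if $M$ is
compact and $\partial M=F$. Hence the covering has degree one.
\end{proof}

\begin{proposition}\label{pr:trefoil}
Let $x_1,x_2,x_3$ be distinct points, in cyclic order on a nontrivial knot $K$
of unit thickness, with pairwise distances less than~$\sqrt3$. Suppose that for
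each $i$ (taken modulo~$3$), every point of $\gamma_i:=\arc{x_{i+1}x_{i+2}}$ is
at distance less than $2$ from~$x_i$. Then $K$ is a trefoil.
\end{proposition}

\begin{proof}
A triangle with sides less than $\sqrt3$ lies in a disk of radius less
than~$1$. So we can choose a basepoint $o\in X$ in all three balls $B(x_i)$.
Let $\mu_i\in G:=\pi_1(X,o)$ be the positive meridian coming from $B(x_i)$. Let
$K'\subset X$ be a close parallel of $K$, and write $y'\in K'$ for the point
corresponding to $y\in K$. Choose a path $\tau_i$ from $o$ to $x_i'$ in
$B(x_i)\setm K$, and set
\[
g_i:=\tau_{i+1}\,\gamma_i'\,\tau_{i+2}^{-1}\in G,
\]
where $\gamma_i'$ is the arc of $K'$ parallel to $\gamma_i$. Sliding a meridian
along $\gamma_i$ shows that $\mu_{i+1}=g_i\mu_{i+2}g_i^{-1}$.

Fix $i$. For $y\in\gamma_i$, call a path from $o$ to $y'$ \emph{short} if it
consists of a path in $B(x_i)\setm K$ followed by a path in $B(y)\setm K$.
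Since $|y-x_i|<2$, the set $(B(x_i)\cap B(y))\setm K$ is nonempty and
connected. So short paths exist. By Lemma~\ref{lem:thick}(1), their homotopy
classes in $X$ are exactly those obtained from any one of them by adding a
power of $\mu_i$ at the start and a power of the meridian at $y$ at the end.

If $z\in\gamma_i$ is close enough to $y$, then a given short path to $y'$,
extended along $K'$, is a short path to~$z'$. Moving along $K'$ carries
meridians to meridians, so it matches all the short classes at $y$ with all
those at~$z$. Since $\gamma_i$ is connected, the same holds for its two ends.
Both $\tau_{i+1}$ and $\tau_{i+2}$ are short, with constant first part. We
conclude that $g_i=\mu_i^{n_i}\mu_{i+2}^{k_i}$ for some integers $n_i$
and~$k_i$. In particular,
\begin{equation}\label{eq:rel}
\mu_{i+1}=\mu_i^{n_i}\,\mu_{i+2}\,\mu_i^{-n_i}\qquad(i=1,2,3).
\end{equation}

Let $H:=\langle\mu_1,\mu_2,\mu_3\rangle$. Its generators are conjugate within
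$H$ and have linking number one with $K$, so its first Betti number is one. It
contains the peripheral subgroup generated by $\mu_1$ and the longitude
$g_3g_1g_2$. By Lemma~\ref{lem:core}, $H=G$. By \eqref{eq:rel}, any two of the
$\mu_i$ then generate~$G$.

Boileau and Zimmermann \cite[Corollary 3.3]{bz} proved that a knot whose group
is generated by two meridians is a two-bridge knot. If its determinant is $D$,
then its double branched cover is a lens space with fundamental group of
order~$D$. So the quotient $\bar G$ of $G$ by the squares of all meridians has
order~$2D$. The only nontrivial two-bridge knots with $D\le3$ are the two
trefoils (see \cite[Chapter 12]{buzi}).

If some $n_i$ is even, then \eqref{eq:rel} identifies the two generators
$\mu_{i+1}$ and $\mu_{i+2}$ in $\bar G$, so $|\bar G|\le2$. If all are odd, then
$\mu_2=\mu_1\mu_3\mu_1$ and $\mu_3=\mu_2\mu_1\mu_2$ in $\bar G$, so
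$(\mu_1\mu_2)^3=1$ and $|\bar G|\le6$. In either case $D\le3$.
\end{proof}

\section{Main results}

We now add the cost of two crossings to the bound~\eqref{eq:fivepi}. The
following calculation will show that little can be saved by distorting the
triangle from the unit equilateral one.

\begin{lemma}\label{lem:calc}
For $0\le t\le\sqrt2-1$ we have $2\phi(1+t)-0.208\,(t+4t^2)>-0.0012$.
\end{lemma}

\begin{proof}
The ratio $\phi'(1+t)/\sqrt t=\sqrt{2+t}/(1+t)$ is decreasing, and hence so is
$\phi(1+t)/t^{3/2}$. At $t=\sqrt2-1$, the latter equals
$(1-\pi/4)(\sqrt2-1)^{-3/2}>0.8$. Also $t^2\le0.644\,t^{3/2}$ on our interval.
So the expression in the lemma is at least $1.06\,t^{3/2}-0.208\,t$. The
minimum of this function is $-\frac4{27}(0.208)^3/(1.06)^2>-0.0012$.
\end{proof}

\begin{theorem}\label{thm:main}
The ropelength of every nontrivial knot is greater than $16.12$.
\end{theorem}

\begin{proof}
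Suppose $K$ is nontrivial, with unit thickness and $L\le16.12$. Take the points
$a,b,c,d,m,p,q$ given by Theorem~\ref{thm:denne} and
Proposition~\ref{pr:locate}. Since $5\pi+2\phi(\sqrt2)>16.13$,
Corollary~\ref{cor:triangle} shows that $s,u,v\in[1,\sqrt2)$. So the triangle
$pcb$ is acute. Write $u=1+t_1$, $v=1+t_2$ and $s=1+t_3$.

The median $\seg{pm}$ splits $\theta_p$ into $\psi:=\angle cpm$ and
$\psi':=\angle bpm$. We divide $K$ into three pairs of arcs.
Lemma~\ref{lem:quad} bounds the first pair below. For the others we apply
Corollary~\ref{cor:excess}, viewing $\arc{cq}$ and $\arc{qb}$ from $p$, viewing
$\arc{dp}$ from $c$, and viewing $\arc{pa}$ from~$b$. This gives
\begin{align}
\len{ac}+\len{bd}&\ge2\pi+2\phi(s),\notag\\
\len{cq}+\len{dp}&\ge2\pi-\psi-\theta_c+2\phi(u),\label{eq:pairu}\\
\len{qb}+\len{pa}&\ge2\pi-\psi'-\theta_b+2\phi(v).\label{eq:pairv}
\end{align}
The sum of these three inequalities is~\eqref{eq:fivepi}.

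Let $h$ be the altitude of the triangle from $p$, let $\chi:=\angle pmb$, and
set
\[
\eta:=\min\bigl\{1,\ s\sin\chi,\ 2h/\sqrt3\bigr\}.
\]
The points $q$ and $d$ lie in the plane of the triangle, both on the side of
the line $pc$ away from~$b$. The arcs $\arc{cq}$ and $\arc{dp}$ are at distance
at least $1$ by Lemma~\ref{lem:quad}. Moreover $2\sin\psi=(s\sin\chi)/u$ and
$\sin\theta_c=h/u$. So if $u\le7/5$, we can apply Lemma~\ref{lem:pair} with
\[
o_1=p,\quad o_2=c,\quad \Gamma_1=\arc{cq},\quad \Gamma_2=\arc{dp},\quad
\lambda=\eta/u.
\]
This adds $0.208\,\eta/u$ to the right side of~\eqref{eq:pairu}. In the same
way, if $v\le7/5$, we may add $0.208\,\eta/v$ to the right side
of~\eqref{eq:pairv}.

Next we estimate $\eta$. The foot of the altitude is within $s/2$ of $b$ or $c$,
so $h^2\ge1-s^2/4$. For $1\le s\le11/7$ we have $(4-s^2)/3\ge(3-s)^2/4$, and
thus $2h/\sqrt3\ge1-t_3/2$. The length $\rho=|p-m|$ of the median satisfies
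\[
u^2-v^2=2\rho s\cos\chi,\qquad
4\rho^2=2u^2+2v^2-s^2\ge u^2+v^2\ge\tfrac12(u+v)^2 .
\]
Hence $s^2\cos^2\chi\le2(u-v)^2$, and so $s^2\sin^2\chi\ge1-2(u-v)^2$. Since
$\min\{1,x\}\ge\min\{1,x^2\}$ for $x\ge0$, we get
\begin{equation}\label{eq:eta}
\eta\ge\min\bigl\{1-t_3/2,\ 1-2(t_1-t_2)^2\bigr\}>0.65.
\end{equation}

Note that $2\phi(7/5)>0.409$, so by \eqref{eq:fivepi} at most one of $u$ and $v$
exceeds~$7/5$. If one does, we use the improved estimate for the other, and
find
\[
L>5\pi+0.409+0.208\cdot0.65/1.4>16.2.
\]
So in fact $u,v\le7/5$, and both improvements apply. Using $1/(1+t)\ge1-t$,
then $\eta\le1$, and then \eqref{eq:eta}, we have
\[
\frac\eta u+\frac\eta v\ \ge\ 2\eta-t_1-t_2\ \ge\ 2-\sum_{i=1}^3(t_i+4t_i^2).
\]
Lemma~\ref{lem:calc} now gives
\begin{align*}
L&\ge5\pi+0.416+\sum_{i=1}^3\bigl(2\phi(1+t_i)-0.208\,(t_i+4t_i^2)\bigr)\\
&>5\pi+0.4124>16.12.
\end{align*}
This contradiction proves the theorem.
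\end{proof}

\begin{theorem}\label{thm:other}
The ropelength of every nontrivial knot other than a trefoil is at least
$14\pi/3+\sqrt3>16.39$.
\end{theorem}

\begin{proof}
Suppose $K$ is nontrivial, with unit thickness and $L<\Lambda$. By
Theorem~\ref{thm:denne} and Corollary~\ref{cor:triangle}, it has three points
$c,b,p$ satisfying the hypotheses of Proposition~\ref{pr:trefoil}. So it is a
trefoil.
\end{proof}

We can combine these theorems with the computer-assisted upper bound
of~\cite{pp}.

\begin{corollary}
Among nontrivial knot types, the least ropelength is attained by the two
trefoils and by no others. It lies between $16.12$ and $16.372$.
\end{corollary}

We do not expect Theorem~\ref{thm:main} to be sharp. Its proof charges for only
two of the three crossings, and at each of these Lemma~\ref{lem:pair} tests the
separation of the strands at a single pair of interior points. By
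Theorem~\ref{thm:other}, any further improvement is a question about the
trefoil alone.

\end{document}
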